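\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\m}{\mathfrak m}
\newcommand{\rk}{\operatorname{rk}}
\begin{document}
\title{Serre's Problem over an Arbitrary Skew-Field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Variables can be eliminated from equations with noncommuting coefficients by
two methods. The first moves the question to the centre by a reduced norm and
then uses resultants and localization. It needs a coefficient ring that is
finite over its centre.

The second method stays inside the skew-field. One makes the data generic,
computes in a free skew-field, and specializes at the end. In this way Gelfand
and Retakh [5], for example, obtained a Vieta theorem that needs neither trace nor
determinant. We apply the second method to Serre's problem on projective modules.

Let $D$ be a skew-field with centre $k$, and consider the ring
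\begin{equation}
D[x_1,\ldots,x_n]
\end{equation}
of polynomials in central variables. Modules will be left modules, and
projective modules will be finitely generated. Every projective module over (1)
is stably free, so it has an integer rank. If $D=k$, it is free, by Quillen [11]
and Suslin [15]. If $D\ne k$ and $n\ge2$, there are non-free projective modules
of rank one, found by Ojanguren and Sridharan [9]. Serre's problem over $D$
therefore asks whether projective modules of rank at least two are free; see
[7] for the history of the subject. The first method gives the following
answer, due to Knus and Ojanguren [6] for $n=2$ and to Suslin [16] in general.

\medskip
{\bf Theorem 1.}
{\it If $[D:k]<\infty$, then every projective module of rank at least two over
the ring (1) is free.}
\medskip

Stafford [14] went beyond finite dimension, assuming instead that the centre is
infinite. This is the closest earlier work. We know it only at second hand, and
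we claim no priority for the solution of Serre's problem when $k$ is infinite.
That hypothesis supplies scalars in general position. It excludes, for example,
free skew-fields over finite fields and the skew-field of fractions of the ring
of additive polynomials over $\overline{\mathbb F}_p$. As far as we know, the
problem has not been solved without a hypothesis on the centre.

We solve it for all skew-fields.

\medskip
{\bf Theorem 2.}
{\it For every skew-field $D$ and every $n$, each projective module of rank at
least two over $D[x_1,\ldots,x_n]$ is free. Thus each projective module is free
or isomorphic to a left ideal with two generators.}
\medskip

By Theorem 1 we may assume that $[D:k]=\infty$. In that case we prove more: the
polynomial ring may be replaced by any commutative algebra. Let $C$ be a
finitely generated commutative $k$-algebra and $P$ a projective module over
$D\otimes_kC$. Define the rank of $P$ at a maximal ideal $\m\subset C$ to be the
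rational number
\[
\rk_\m P=\frac{\dim_D P/\m P}{\dim_k C/\m}.
\]
We write $\rk P>1$ if $\rk_\m P>1$ for all $\m$.

\medskip
{\bf Theorem 3.}
{\it Let $[D:k]=\infty$, let $C$ be a commutative $k$-algebra, and put
$R=D\otimes_kC$.

(a) The stable rank of $R$ is at most two. That is, if $Ra+Rb+Rc=R$, then
$R(a+fc)+R(b+gc)=R$ for some $f,g\in R$.

(b) Let $C$ be finitely generated and let $P$ be projective with $\rk P>1$.
Then $P$ has a direct summand isomorphic to $R$. If $P\oplus L\cong Q\oplus L$
with $L$ projective, then $P\cong Q$.}
\medskip

The dimension of $C$ plays no part here, whereas the bounds in the theorems of
Serre and Bass [2], and in their noncommutative versions [12], grow with the
dimension. The hypothesis on $D$ cannot be dropped, since
$\mathbb R[x_1,\ldots,x_n]$ has stable rank $n+1$ [18]. The model for a bound
independent of dimension is Stafford's theorem on Weyl algebras [13].

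The Vieta theorem for two generic roots is a linear relation between $t-y_1$
and $t-y_2$, with coefficients rational in $y_1,y_2$. We take a relation of the
same kind between generic polynomials in any number of variables and
differentiate it with respect to the $y_i$. This shows that the polynomials
generate the unit ideal (sections 3 and 4). When $k$ is infinite, we then
specialize the $y_i$ to elements of $D$. When $k$ is finite, we substitute
polynomials for them (sections 5 and 6). The use of polynomials in place of
generic scalars is familiar from Nagata's proof of the normalization lemma and
from Poonen's Bertini theorem [10].

\medskip
{\bf 1}. We begin with free skew-fields. In sections 1--6 we assume that
$[D:k]=\infty$. Unmarked tensor products are over $k$. For central
indeterminates $\mu=(\mu_1,\ldots,\mu_r)$, we denote by $D(\mu)$ the Ore
skew-field of fractions of $D[\mu]$. Its centre is $k(\mu)$.

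\medskip
{\bf Definition.}
{\it Let $F=D_k\langle y_1,\ldots,y_l\rangle$ be the free product of the
$k$-algebras $D$ and $k\langle y_1,\ldots,y_l\rangle$. An $r\times r$ matrix
over $F$ is full if it is not a product of an $r\times(r-1)$ matrix and an
$(r-1)\times r$ matrix. The free skew-field $U$ is the ring obtained from $F$
by universally inverting all full matrices.}
\medskip

We use two facts from [4, Chapters 4--6]. The second is Cohn's specialization
lemma, which goes back to Amitsur [1].

\begin{itemize}
\item[(F1)] $U$ is a skew-field, and it contains $F$ and is generated by it.
\item[(F2)] If the centre $k$ of $D$ is infinite and $[D:k]=\infty$, then every
full matrix over $F$ becomes invertible for some values of the $y_i$ in $D$.
\end{itemize}

{\bf Remark.} Suppose that some elements of $F\otimes C$ generate the unit left
ideal of $U\otimes C$. The ring $U$ is the direct limit of the rings obtained
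by inverting finitely many full matrices, so this already holds at a finite
stage. Let $\Phi$ be the diagonal sum of the matrices inverted there. It is
invertible over $U$, hence full. Under any homomorphism of $k$-algebras $F\to E$
that makes $\Phi$ invertible, our elements generate the unit left ideal of
$E\otimes C$. We call $\Phi$ a {\it certificate} for them.

\medskip
{\bf Lemma 1.}
{\it (a) Let $W$ be a $U$-bimodule on which $k$ acts centrally, and let
$z_1,\ldots,z_l\in W$. There is a unique derivation $U\to W$ that vanishes on
$D$ and sends $y_i$ to $z_i$.

(b) The centre of $U$ is $k$.}
\medskip

{\it Proof.} (a) Make $U\oplus W$ a ring with $W^2=0$. The homomorphism
$F\to U\oplus W$ given by $d\mapsto(d,0)$, $y_i\mapsto(y_i,z_i)$ inverts all
full matrices, so it extends to $U$. Its second component is the derivation.
Uniqueness follows from (F1).

(b) Let $\delta:U\to(U\otimes U)^l$ be the derivation that sends $y_i$ to
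$1\otimes1$ in the $i$th place. By uniqueness, every derivation as in (a) is
$\delta$ followed by a bimodule map. Let $\zeta$ be central in $U$. Write a
component of $\delta\zeta$ as $\sum u_j\otimes v_j$, with the $v_j$ independent
over $k$. Differentiating $d\zeta=\zeta d$ gives
\[
\sum du_j\otimes v_j=\sum u_j\otimes v_jd\qquad(d\in D).
\]
So the $k$-span of the $u_j$ is a left $D$-space. It is zero, because
$[D:k]=\infty$. Hence $\delta\zeta=0$, and the derivation
$u\mapsto u\otimes1-1\otimes u$ with values in $U\otimes_DU$ also kills
$\zeta$. This means that $\zeta\in D$, and so $\zeta\in k$. \hfill$\square$

\medskip
The following form of (F2) holds for every centre.

\medskip
{\bf Lemma 2.}
{\it Let $\Phi$ be a full matrix over $F$. There is a finite-dimensional
$k$-subspace $V_0\subset D$ with the following property. If the $k$-span of
$v_1,\ldots,v_q\in D$ contains $V_0$, then $\Phi$ is invertible over $D(\mu)$
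at $y_i=\sum_j\mu_{ij}v_j$, where the $\mu_{ij}$ are central indeterminates.}
\medskip

{\it Proof.} The ring $D(t)_{k(t)}\langle y_1,\ldots,y_l\rangle$ maps to the
skew-field $U(t)$, where $\Phi$ is invertible. So $\Phi$ is full over this
ring. By (F2), it is invertible at a point $\eta\in D(t)^l$. Invertibility is
an open condition in the $t$-adic topology of $D((t))$. Truncating the series,
we may assume that all $\eta_i$ lie in $D[t,t^{-1}]$.

Let $V_0$ be spanned by their coefficients. Then
$\eta_i=\sum_j\omega_{ij}v_j$ with $\omega_{ij}\in k(t)$. The matrix
$\Phi(\sum_j\mu_{ij}v_j)$ is invertible at $\mu=\omega$, hence invertible over
the power series ring $D(t)[[\mu-\omega]]$. It therefore has zero kernel over
$D[\mu]$, and is invertible over $D(\mu)$. \hfill$\square$

\medskip
{\bf 2}. We now state Theorem 3 in terms of matrices. Let $C$ be a finitely
generated commutative $k$-algebra and $R=D\otimes C$. A column over $R$ is
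{\it unimodular} if its entries generate $R$ as a left ideal.

Every projective module is a module of rows $P=R^Ne$, where $e$ is an
idempotent $N\times N$ matrix. Every homomorphism $P\to R$ has the form
$p\mapsto pa$ for a column $a$. It is surjective exactly when $ea$ is
unimodular.

\medskip
{\bf Theorem 4.}
{\it Let $P=R^Ne$ and $\rk P>1$. Let $a$ be a column of length $N$ over $R$,
and let $c\in R$. Suppose that $c$ and the entries of $ea$ generate $R$ as a
left ideal. Then
\begin{equation}
e(a+fc)
\end{equation}
is unimodular for some column $f$ over $R$. If $k$ is infinite, the entries of
$f$ can be taken in $D$.}
\medskip

The condition $\rk P>1$ is preserved when $D$ is replaced by $U$. It is also
preserved when $C$ is replaced by a finitely generated commutative $C$-algebra
$C'$. Indeed, a maximal ideal $\m'\subset C'$ lies over a maximal ideal
$\m\subset C$, and the fibre at $\m'$ is $(P/\m P)\otimes_{C/\m}C'/\m'$.

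\medskip
{\bf 3}. Two examples show how noncommutativity enters. In both, $e$ is the
identity matrix of order two, and $I$ is the left ideal generated by the
entries $A_1,A_2$ of (2).

\medskip
{\bf Example.} Let $C=k[x_1,x_2,x_3]/(x_1^2+x_2^2+x_3^2-1)$. Take
$A_1=x_1+f_1x_3$ and $A_2=x_2+f_2x_3$, where $f_1,f_2\in D$ do not commute.
Then
\[
A_1A_2-A_2A_1=(f_1f_2-f_2f_1)x_3^2,\qquad
x_i^2=(x_i-f_ix_3)A_i+f_i^2x_3^2\quad(i=1,2).
\]
So $I$ contains $x_1^2,x_2^2,x_3^2$, and hence $1$.

\medskip
{\bf Example.} Over $U[t]$, take $A_1=t-y_1$ and $A_2=t-y_2$. Let $v=y_2-y_1$
be the Vandermonde quasideterminant. The Vieta theorem [5] gives
\begin{equation}
(t-vy_2v^{-1})A_1=(t-vy_1v^{-1})A_2 .
\end{equation}
For $z\in U$, apply the derivation with $\partial y_1=z$ and $\partial y_2=0$.
We obtain
\[
(t-vy_2v^{-1})\,z=\partial(vy_1v^{-1})A_2-\partial(vy_2v^{-1})A_1\in I .
\]
Since $z$ is arbitrary, the {\it left} ideal $I$ contains the {\it two-sided}
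ideal generated by the Vieta factor $t-vy_2v^{-1}$.

\medskip
In this example it is obvious that $I$ is the unit ideal. But the computation
used only the existence of a relation (3) with coefficients in the free
skew-field, and such relations exist in general.

\medskip
{\bf 4}. Put $S=U\otimes C$. This ring is Noetherian. Since $U$ is simple with
centre $k$, every nonzero two-sided ideal of $S$ contains a nonzero element of
$C$. The next lemma provides the analogue of (3).

\medskip
{\bf Lemma 3.}
{\it Let $C\ne0$, and let $P$ be a projective $S$-module with $\rk P>1$. Then
every homomorphism $P\to S$ has a nonzero kernel.}
\medskip

{\it Proof.} Suppose that $P\subset S$. Choose a maximal ideal $\m\subset C$
and put $h(s)=\dim_kC/\m^s$. The Rees ring $U\otimes\bigoplus_s\m^s$ is
Noetherian. So the Artin--Rees argument gives an $s_0$ with
$P\cap\m^{s+s_0}S\subset\m^sP$ for all $s$. Since $P$ is flat over $C$,
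\[
(\rk_\m P)\,h(s)=\dim_UP/\m^sP\le\dim_US/\m^{s+s_0}S=h(s+s_0).
\]
For large $s$, the function $h$ is a nonzero polynomial. Letting $s\to\infty$
gives $\rk_\m P\le1$, a contradiction. \hfill$\square$

\medskip
Let $y=(y_1,\ldots,y_N)^T$ be a column of distinct free generators of $U$.
There may be further generators. Call an element of $S$ {\it independent of}
$y$ if it lies in the subring generated by $D$, $C$ and these further
generators.

\medskip
{\bf Theorem 5.}
{\it Let $e,a,c$ satisfy the hypotheses of Theorem 4 over $S$, with all entries
independent of $y$. Then $A=e(a+yc)$ is unimodular over $S$.}
\medskip

{\it Proof.} Let $I$ be the left ideal generated by the entries of $A$. By
hypothesis,
\begin{equation}
I+Sc=S.
\end{equation}
Suppose that $I\ne S$. Then $I\cap C$ is a proper ideal of $C$, and $I$
contains the two-sided ideal of $S$ that it generates. Passing to the quotient,
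we may assume that $C\ne0$ and $I\cap C=0$.

By Lemma 3 there is a nonzero row $p=(p_1,\ldots,p_N)$ with
\begin{equation}
pe=p,\qquad pA=0 .
\end{equation}
Fix $i$ with $p_i\ne0$, and let $z\in U$. Let $\partial$ be the derivation of
$U$ that sends $y_i$ to $z$ and kills $D$ and all other generators. Extend it
$C$-linearly to $S$. It kills $e$, $a$ and $c$. Differentiating $pA=0$ gives
\[
(\partial p)A+p_izc=0 .
\]
So $p_izc\in I$ for every $z\in U$. Since $C$ is central and $I$ is a left
ideal, it follows that $(Sp_iS)c\subset I$.

The ideal $Sp_iS$ contains a nonzero element $\gamma\in C$. By (4),
\[
\gamma\in\gamma I+S\gamma c\subset I .
\]
This contradicts $I\cap C=0$. \hfill$\square$

\medskip
{\it Proof of Theorem 4 for infinite $k$.} By Theorem 5, the entries of
$e(a+yc)$ have a certificate $\Phi$. By (F2), there is a column $f$ over $D$ at
which $\Phi$ is invertible. Then (2) is unimodular. \hfill$\square$

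\medskip
{\bf 5}. For finite $k$ we cannot use (F2) in this way. We first construct a
linear family of columns $f$ in which unimodularity fails only in large
codimension.

A finitely generated module $M$ over a polynomial ring over $D$ has a Hilbert
function. Its value at $s$ is the $D$-dimension of the space obtained by
applying the polynomials of degree at most $s$ to a fixed finite set of
generators. As in the commutative case, it is a polynomial for large $s$. Its
degree is denoted by $\dim M$, and we put $\dim0=-1$. The leading term does not
depend on the generators. For modules of dimension at most $r$, the coefficient
of $s^r$ is additive in exact sequences. In particular,
\begin{equation}
\dim M/\zeta M<\dim M
\end{equation}
if $M\ne0$ and the central element $\zeta$ acts injectively on $M$.

Write $C=k[x]/\mathfrak c$, where $x=(x_1,\ldots,x_n)$. Let $e,a,c$ be as in
Theorem 4, and lift their entries to $D[x]$. Given columns $w_1,\ldots,w_m$ of
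length $N$ over $D$, let $I\subset D[x,\lambda_1,\ldots,\lambda_m]$ be the left
ideal generated by $\mathfrak c$ and the entries of
\begin{equation}
e\bigl(a+(\lambda_1w_1+\ldots+\lambda_mw_m)c\bigr).
\end{equation}

\medskip
{\bf Lemma 4.}
{\it The columns $w_j$ can be chosen so that $\dim D[x,\lambda]/I\le m-1$.}
\medskip

{\it Proof.} Take $n+1$ columns $y^{(0)},\ldots,y^{(n)}$ of free generators,
and central variables $\xi_1,\ldots,\xi_n$. Apply Theorem 5 to the algebra
$C[\xi]$ and the column $y^{(0)}$, with $a$ replaced by
$a+\sum_{i\ge1}\xi_iy^{(i)}c$. It shows that
\begin{equation}
e\bigl(a+(y^{(0)}+\xi_1y^{(1)}+\ldots+\xi_ny^{(n)})c\bigr)
\end{equation}
is unimodular over $U\otimes C[\xi]$. Apply Lemma 2 to a certificate for (8),
taking $q>n$. Let $w_1,\ldots,w_m$, with $m=Nq$, be the columns that have one
of $v_1,\ldots,v_q$ in one place and zeros elsewhere. Then (8) is unimodular
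over $D(\mu)\otimes C[\xi]$ at
\begin{equation}
y^{(i)}=\sum_{j=1}^m\mu_{ij}w_j\qquad(0\le i\le n),
\end{equation}
where the $\mu_{ij}$ are independent central indeterminates.

Let $g=(g_{ij})$ be an $m\times m$ matrix of central indeterminates, and put
$D'=D(g)$. Extend scalars to $D'$ and introduce variables $\nu_i$ by
$\lambda_j=\sum_i\nu_ig_{ij}$. Neither operation changes the Hilbert function.
Let $I'\subset D'[x,\nu]$ be the resulting left ideal.

Let $T\subset\{1,\ldots,m\}$ have $n$ elements. Then
\[
\lambda_j=\mu_{0j}+\sum_{i\in T}\nu_ig_{ij},\qquad\mbox{where}\quad
\mu_{0j}=\sum_{i\notin T}\nu_ig_{ij}.
\]
Since $m>n$, the elements $\mu_{0j}$ and $g_{ij}$ with $i\in T$ are
algebraically independent over $k$. So over the skew-field
$D'(\nu_i:i\notin T)$ the column (7) has the form (8), (9), with the $\nu_i$
for $i\in T$ in the role of $\xi$. Hence $I'$ generates the unit ideal over
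this skew-field. Clearing denominators on the left, we find a nonzero
polynomial
\[
h_T\in I'\cap D'[\nu_i:i\notin T].
\]

Let $b$ exceed the degrees of all the $h_T$, and fix a monomial order that
refines degree. By division, the polynomials of degree at most $s$ are spanned
modulo $I'$ by those monomials of degree at most $s$ that are not divisible by
the leading monomial of any $h_T$. Any $m$ of the $n+m$ variables $x,\nu$
include the set $\{\nu_i:i\notin T\}$ for some $T$. So each of these monomials
has at most $m-1$ exponents that are $\ge b$. Their number is $O(s^{m-1})$.
\hfill$\square$

\medskip
{\bf 6}. We now replace the $\lambda_j$, one at a time, by polynomials in $x$.
The danger is that at some closed point every value in the finite residue field
is forbidden. This cannot happen, because (7) is linear in $\lambda$.

\medskip
{\bf Lemma 5.}
{\it Let $k$ be finite and $B=D[x,\lambda_1,\ldots,\lambda_j]$, with $j\ge1$.
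Let $J\subset B$ be a left ideal generated by elements of degree at most one in
$\lambda_j$, and put $M=B/J$. If $\dim M\le j-1$, then there is a
$\tau\in k[x]$ with
\[
\dim M/(\lambda_j-\tau)M\le j-2 .
\]}

{\it Proof.} Let $Z=k[x,\lambda_1,\ldots,\lambda_j]$. In a nonzero $B$-module,
choose a nonzero element whose annihilator $\mathfrak P\subset Z$ is maximal
among such annihilators. Then $\mathfrak P$ is prime, and it is the annihilator
of every nonzero element of the submodule generated by the chosen element.
Since $B$ is Noetherian, $M$ has a finite filtration whose factors $L_i$ are of
this kind, with primes $\mathfrak P_i$.

By (6) and right exactness, it suffices to have
$\lambda_j-\tau\notin\mathfrak P_i$ whenever $\dim L_i=j-1$. We consider only
these indices $i$. The set
\[
X_i=\{\tau\in k[x]:\lambda_j-\tau\in\mathfrak P_i\}
\]
is empty or is a coset of the prime ideal
$\mathfrak p_i=\mathfrak P_i\cap k[x]$.

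Let $\m\subset k[x]$ be a maximal ideal, and put $d=\dim_kk[x]/\m$. We claim
that {\it at most $d$ cosets of $\m$ occur among the $X_i$}.

Put $\lambda'=(\lambda_1,\ldots,\lambda_{j-1})$ and $E=D(\lambda')$. Denote the
exact functor $E\otimes_{D[\lambda']}(-)$ by a tilde. Let $z$ be any of the
variables $x_1,\ldots,x_n,\lambda_j$. Then $J\cap D[\lambda',z]\ne0$, since
otherwise $\dim M\ge j$. So a monic polynomial in $E[z]$ kills the generator of
$\widetilde M$. It follows that $\dim_E\widetilde M<\infty$.

Suppose that $X_i=\tau+\m$. Then $L_i$ is killed by the maximal ideal
$\mathfrak n_\tau=(\m,\lambda_j-\tau)$ of $k[x,\lambda_j]$, so it is finitely
generated over $D[\lambda']$. It has dimension $j-1$, so it is not a torsion
module over $D[\lambda']$. Thus $\widetilde L_i$ is a nonzero subquotient of
$\widetilde M$ killed by $\mathfrak n_\tau$. Apply Fitting's decomposition to
the generators of $\mathfrak n_\tau$, which are central. It gives a nonzero
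direct summand of $\widetilde M$ on which $\mathfrak n_\tau$ is nilpotent.
Hence $\widetilde M/\mathfrak n_\tau\widetilde M\ne0$. Distinct cosets give
comaximal ideals $\mathfrak n_\tau$. So the number of cosets that occur is at
most $\dim_E\widetilde M/\m\widetilde M$.

The module $\widetilde M/\m\widetilde M$ is the quotient of the free
$E[\lambda_j]$-module $E[\lambda_j]\otimes k[x]/\m$, of rank $d$, by relations
of degree at most one. It is finite-dimensional, so some $d$ of these relations
are independent over $E[\lambda_j]$. The elements of degree at most $s$ in the
free module form an $E$-space of dimension $d(s+1)$. Multiplying the $d$
relations by $1,\lambda_j,\ldots,\lambda_j^{s-1}$ gives $ds$ independent
relations in this space. As $s$ is arbitrary,
$\dim_E\widetilde M/\m\widetilde M\le d$. This proves the claim.

The ideal $\m$ has $|k|^d>d$ cosets. So for each maximal ideal among the
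$\mathfrak p_i$ we can choose a coset that does not occur. By the Chinese
remainder theorem, the chosen cosets intersect in a coset $Y$ of an ideal of
finite index in $k[x]$. If no $\mathfrak p_i$ is maximal, take $Y=k[x]$. The
remaining $\mathfrak p_i$ have infinite index, since a finite domain is a
field. By Neumann's lemma [8], a group is not covered by finitely many cosets
of subgroups of infinite index. So some $\tau\in Y$ lies in no $X_i$.
\hfill$\square$

\medskip
{\it Proof of Theorem 4 for finite $k$.} Start with the ideal $I$ of Lemma 4,
and apply Lemma 5 for $j=m,m-1,\ldots,1$. At each step, substitute the
polynomial $\tau_j$ so obtained for $\lambda_j$. The generators remain of
degree at most one in the remaining $\lambda$'s. The new quotient has the same
dimension over the smaller polynomial ring as over the larger one, because the
substitution changes degrees by at most a constant factor.

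After the last step the quotient has dimension $-1$, so it is zero. Thus (2) is
unimodular for $f=\tau_1w_1+\ldots+\tau_mw_m$. \hfill$\square$

\medskip
{\bf 7}. We deduce Theorems 2 and 3. The passage from Theorem 4 to cancellation
is the usual one, due to Bass [2].

\medskip
{\it Proof of Theorem 3.} (a) The equality $Ra+Rb+Rc=R$ already holds over a
finitely generated subalgebra of $C$. Apply Theorem 4 there, with $e$ the
identity matrix of order two.

(b) Theorem 4 with $a=0$ and $c=1$ gives a surjection $P\to R$, which splits.

For cancellation, add a complement to $L$ to make it free, and remove one copy
of $R$ at a time. This reduces the statement to $L=R$. Then $Q$ is isomorphic
to the kernel of a surjection
\[
\sigma:P\oplus R\to R,\qquad\sigma(p,r)=pa+rc .
\]
By Theorem 4, the map $\varphi(p)=p(a+fc)$ from $P$ to $R$ is surjective for
some $f$. Choose $p_0\in P$ with $\varphi(p_0)=1$. Define automorphisms of
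$P\oplus R$ by
\[
\alpha(p,r)=(p,\,r+pf),\qquad\beta(p,r)=(p+r(1-c)p_0,\,r).
\]
Then $\sigma\alpha\beta(p,r)=\varphi(p)+r$. The kernel of this map is
isomorphic to $P$. \hfill$\square$

\medskip
We recall from [3] that if $A$ is left Noetherian of finite global dimension,
then $K_0(A[t])=K_0(A[t,t^{-1}])=K_0(A)$ and $K_1(A[t])=K_1(A)$.

\medskip
{\it Proof of Theorem 2.} Let $R$ be the ring (1). Since $K_0(R)=K_0(D)$, a
projective module of rank $r$ satisfies $P\oplus R^s\cong R^{r+s}$ for some
$s$. In particular $\rk_\m P=r$ for all $\m$. If $r\ge2$, then $P\cong R^r$, by
Theorem 1 when $[D:k]<\infty$ and by Theorem 3(b) otherwise.

If $r=1$, then $P\oplus R\cong R^2$, so $P$ has two generators. It is
torsion-free of rank one, so any nonzero homomorphism $P\to R$ identifies it
with a left ideal. If $r=0$, then $P=0$. \hfill$\square$

\medskip
For $[D:k]=\infty$, the same proof applies when some of the $x_i$ are inverted.
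We finish with two further consequences. The second is the analogue over $D$ of
the Bass--Quillen property.

\medskip
{\bf Theorem 6.}
{\it Let $[D:k]=\infty$.

(a) For $r\ge3$, every invertible $r\times r$ matrix over $D[x_1,\ldots,x_n]$
is a product of elementary matrices and a matrix
$\operatorname{diag}(u,1,\ldots,1)$ with $u\in D^*$.

(b) Let $C$ be a smooth finitely generated $k$-algebra. Every projective module
$P$ over $(D\otimes C)[x_1,\ldots,x_n]$ with $\rk P>1$ is extended from
$D\otimes C$.}
\medskip

{\it Proof.} (a) By Vaserstein's theorem [17], the map
$GL_r(R)/E_r(R)\to K_1(R)$ is bijective when $r$ exceeds the stable rank of
$R$. Use Theorem 3(a), the equality $K_1(D[x])=K_1(D)$, and the surjectivity of
$D^*\to K_1(D)$.

(b) The algebra $C$ has a finite projective resolution over $C\otimes C$.
Tensoring it over $C$ with any $D\otimes C$-module gives a projective
resolution of that module. So $D\otimes C$ has finite global dimension, and $P$
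is stably isomorphic to the module extended from $P/(x_1,\ldots,x_n)P$. By
Theorem 3(b), the two modules are isomorphic. \hfill$\square$

\begin{thebibliography}{99}
\bibitem{1} S. A. Amitsur, Rational identities and applications to algebra and
geometry, J. Algebra 3 (1966), 304--359.
\bibitem{2} H. Bass, $K$-theory and stable algebra, Publ. Math. IHES 22 (1964),
5--60.
\bibitem{3} H. Bass, A. Heller and R. G. Swan, The Whitehead group of a
polynomial extension, Publ. Math. IHES 22 (1964), 61--79.
\bibitem{4} P. M. Cohn, {\it Skew Fields: Theory of General Division Rings},
Cambridge University Press, 1995.
\bibitem{5} I. Gelfand and V. Retakh, Noncommutative Vieta theorem and
symmetric functions, arXiv preprint, July 1995.
\bibitem{6} M.-A. Knus and M. Ojanguren, Modules and quadratic forms over
polynomial algebras, Proc. Amer. Math. Soc. 66 (1977), 223--226.
\bibitem{7} T. Y. Lam, {\it Serre's Problem on Projective Modules}, Springer,
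2006.
\bibitem{8} B. H. Neumann, Groups covered by permutable subsets, J. London
Math. Soc. 29 (1954), 236--248.
\bibitem{9} M. Ojanguren and R. Sridharan, Cancellation of Azumaya algebras,
J. Algebra 18 (1971), 501--505.
\bibitem{10} B. Poonen, Bertini theorems over finite fields, Ann. of Math. 160
(2004), 1099--1127.
\bibitem{11} D. Quillen, Projective modules over polynomial rings, Invent.
Math. 36 (1976), 167--171.
\bibitem{12} J. T. Stafford, Stable structure of noncommutative Noetherian
rings, J. Algebra 47 (1977), 244--267.
\bibitem{13} J. T. Stafford, Module structure of Weyl algebras, J. London Math.
Soc. (2) 18 (1978), 429--442.
\bibitem{14} J. T. Stafford, Projective modules over polynomial extensions of
division rings, Invent. Math. 59 (1980), 105--117.
\bibitem{15} A. A. Suslin, Projective modules over polynomial rings are free,
Soviet Math. Dokl. 17 (1976), 1160--1164.
\bibitem{16} A. A. Suslin, The structure of projective modules over polynomial
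rings in the case of a noncommutative ring of coefficients, Trudy Mat. Inst.
Steklov. 148 (1978), 233--252.
\bibitem{17} L. N. Vaserstein, On the stabilization of the general linear group
over a ring, Mat. Sb. 79 (1969), 405--424.
\bibitem{18} L. N. Vaserstein, Stable rank of rings and dimensionality of
topological spaces, Funct. Anal. Appl. 5 (1971), 102--110.
\end{thebibliography}
\end{document}
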